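\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{situation}[theorem]{Situation}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\Fbar}{\overline{\mathbf{F}}_p}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rK}{\mathrm{K}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cont}{\mathrm{cont}}
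\newcommand{\syn}{\mathrm{syn}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Fil}{Fil}

\begin{document}

\title[Algebraization and $p$-adic Jacobi inversion]{Algebraization of cycle classes and $p$-adic Jacobi inversion for Calabi--Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the algebraization problem of Bloch, Esnault, and Kerz to every finite order for Calabi--Yau threefolds over the Witt vectors of a finite field. After one finite unramified extension, independent of $n$, every $\rK_0$-class on the reduction modulo $p^n$ extends to the whole threefold. The proof represents such a class by infinitesimally rigid nodal curves, built from the lines in projective space over a ring of truncated Witt vectors. As an application, for $p>9$ the image of the $p$-adic Abel--Jacobi map on one-cycles spans its target over $\bQ_p$.
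\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper we show that algebraic cycles on a $p$-adic Calabi--Yau threefold can be prescribed modulo any power of $p$, and we deduce a $p$-adic form of Jacobi inversion for its one-cycles. The main ingredient is a construction of rigid curves in characteristic $p$ whose lifts can be controlled to any finite order.

\subsection{The algebraization problem}

Let $\kappa$ be a finite field of characteristic $p$, let $W=W(\kappa)$ be its ring of Witt vectors, and let $K=W[1/p]$. For a smooth projective $W$-scheme $\cX$, write $X_n$ for its reduction modulo $p^n$ and $X=X_1$ for its special fiber. Motivated by the $p$-adic variational Hodge conjecture of Fontaine and Messing, Bloch, Esnault, and Kerz \cite{BEK} proposed to construct cycles on $\cX$ by lifting classes successively along the two maps
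\[
\rK_0(\cX)\longrightarrow \varprojlim_n \rK_0(X_n)\longrightarrow \rK_0(X).
\]
They determined the rational image of the second map in terms of the Hodge filtration when $p$ is large, and the restriction on $p$ has since been removed \cite{Bei, AMMN}. They left the first map open.

\begin{question}[Algebraization problem]\label{q-alg}
How far is the map $\rK_0(\cX)\to\varprojlim_n\rK_0(X_n)$ from being surjective?
\end{question}

The difficulty is that a compatible system of $\rK_0$-classes need not come from a compatible system of vector bundles. The closest earlier results known to us are the following:
\begin{itemize}
\item For line bundles the analogous map is bijective, by Grothendieck's existence theorem \cite[5.1.4]{EGA}.
\item For relative zero-cycles, L\"uders \cite{Lud1, Lud2} proved surjectivity at each finite level for cohomological Chow groups.
\item In equal characteristic $0$, surjectivity fails for a constant family of abelian surfaces \cite[Appendix~B]{BEK0}.
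\end{itemize}
The first case beyond divisors and zero-cycles is that of one-cycles on threefolds. We treat the following class.

\begin{definition}\label{def-CY}
A \emph{Calabi--Yau threefold over $W$} is a smooth projective $W$-scheme whose special fiber $X$ is a geometrically connected threefold with
\[
\omega_X\cong\cO_X,\qquad \rH^1(X,\cO_X)=0,\qquad \rH^0(X,T_X)=0.
\]
\end{definition}

For example, a smooth quintic in $\bP^4_W$ satisfies these conditions. In characteristic $0$ the last condition follows from the first two by Hodge symmetry.

\begin{theorem}\label{thm-main}
Let $\cX$ be a Calabi--Yau threefold over $W$. There is a finite extension $\kappa'/\kappa$ such that, for every algebraic extension $k/\kappa'$ and every $n\geq1$, the restriction map
\[
\rK_0(\cX_{W(k)})\longrightarrow \rK_0(\cX_{W_n(k)})
\]
is surjective. In particular, the cokernels of the maps $\rK_0(\cX)\to\rK_0(X_n)$ are all killed by the integer $e=[\kappa':\kappa]$.
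\end{theorem}

Thus the map in Question~\ref{q-alg} has dense image after a finite unramified extension. The theorem is integral and holds for every prime $p$. Density cannot be improved to surjectivity: for $p>9$ the map to the inverse limit is never surjective, even rationally (Remark~\ref{rem-sharp}).

\begin{remark}
The conjecture of Fontaine and Messing concerns only rational cohomology classes. For Calabi--Yau threefolds it gives no new cycles, because the even cohomology is generated by divisors. The content of Theorem~\ref{thm-main} lies in the homologically trivial classes, and in the freedom to let $n$ grow.
\end{remark}

\subsection{Jacobi inversion over $p$-adic fields}

Homologically trivial cycles of codimension $2$ are measured by the $p$-adic Abel--Jacobi map
\[
\AJ_p\colon \CH^2(\cX_K)_{\hom}\longrightarrow \rH^3_{\dR}(\cX_K)/\Fil^2.
\]
The Bloch--Kato exponential \cite{BK} identifies its target with $\rH^1_f(K,\rH^3(\cX_{\overline K},\bQ_p(2)))$, and $\AJ_p$ with the \'etale Abel--Jacobi map; see \cite{Bes, NN}. For divisors, the image of the corresponding map is a lattice, because the Picard variety has many $K$-points. This is the $p$-adic counterpart of Jacobi's inversion theorem. When $h^{3,0}\neq0$ there is no abelian variety accounting for $\rH^3$. Nevertheless, Theorem~\ref{thm-main} and the results of \cite{BEK} give the following.

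\begin{theorem}\label{thm-AJ}
Let $\cX$ be a Calabi--Yau threefold over $W$, and assume $p>9$. Then
\[
\AJ_p\colon \CH^2(\cX_K)_{\hom}\otimes\bQ_p\longrightarrow \rH^3_{\dR}(\cX_K)/\Fil^2
\]
is surjective.
\end{theorem}

No extension of $K$ is needed here. The conditions of Definition~\ref{def-CY} spread out from characteristic $0$, so we obtain:

\begin{corollary}
Let $Y$ be a smooth projective geometrically connected threefold over a number field $E$, with $\omega_Y\cong\cO_Y$ and $\rH^1(Y,\cO_Y)=0$. For all but finitely many places $v$ of $E$, the $p$-adic Abel--Jacobi map of $Y_{E_v}$ is surjective after tensoring with $\bQ_p$, where $p$ is the residue characteristic of $v$. In particular, for these places,
\[
\dim_{\bQ}\CH^2(Y_{E_v})_{\hom}\otimes\bQ\ \geq\ [E_v:\bQ_p]\,(h^{2,1}(Y)+1).
\]
\end{corollary}

Over the complex numbers, the abundance of Abel--Jacobi invariants on very general Calabi--Yau threefolds is due to Clemens \cite{Cle} for quintics and to Voisin \cite{Voi} in the nonrigid case. Their arguments vary the threefold in moduli. Theorem~\ref{thm-AJ} concerns a fixed threefold over a fixed $p$-adic field, and it includes the rigid case.

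\subsection{Rigid curves}

We sketch the proof of Theorem~\ref{thm-main}. It suffices to lift the class of a smooth curve $C\subset X_n$. The curve itself may be obstructed. We add curves whose classes visibly lift, and glue them to $C$ and to each other at some of their intersection points. On a Calabi--Yau threefold, the obstructions of an immersed nodal curve are dual to its first-order deformations. So it is enough to make the special fiber of the glued curve infinitesimally rigid.

There are two parts to this. First, a residue computation shows that if the incidence conditions at the chosen points form a basis for the dual of the space of deformations of the components, then no node can be smoothed (Proposition~\ref{prop-glue}). We may therefore impose as many incidences as we like, and afterwards retain a basis.

Second, we need a finite configuration containing $C$ whose incidences hold modulo $p^n$ and allow no first-order motion modulo $p$. We choose a finite map $\pi$ to $\bP^3$ and pull back \emph{all} lines defined over a finite ring $W_n(\bF_q)$. This ring has no nonzero derivations, and as a result the only motions of these curves come from moving $\pi$ (Proposition~\ref{prop-net}). We tie $C$ to them using preimages of rational curves, and we eliminate the motions of $\pi$ using $\rH^0(X,T_X)=0$. Throughout we control the field of definition independently of $n$, as Theorem~\ref{thm-AJ} requires.

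Several ingredients are classical. The description of the normal bundle at a node is that of Hartshorne and Hirschowitz \cite{HH}, and the residue argument is of the kind used by Mumford for theta characteristics \cite{Mum}. Recovering a ring from incidences goes back to von Staudt, and its use to prescribe deformation spaces to Mn\"ev; see \cite{Vak}. The reduction to smooth curves follows Kleiman \cite{Kle}. The strategy is analogous to Ramakrishna's method of lifting Galois representations by killing dual Selmer groups with auxiliary primes \cite{Ram}, in the form modulo $p^n$ due to Khare, Larsen, and Ramakrishna \cite{KLR}.

\subsection{Further directions}

Our argument uses that the base is unramified, since truncations of a ramified ring of integers have nonzero derivations into the residue field. It also excludes threefolds with vector fields.

\begin{question}
Does Theorem~\ref{thm-AJ} hold over ramified fields, or for abelian threefolds?
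\end{question}

We do not expect it to hold for arbitrary threefolds, because the complex Abel--Jacobi map of a very general hypersurface of degree at least $6$ in $\bP^4$ has torsion image, by a theorem of Green and Voisin \cite{Gre}.

\subsection{Organization of the paper}

In \S\ref{sec-rigid} we discuss lifting and gluing of immersed curves. In \S\ref{sec-lines} we construct the auxiliary curves and determine the motions of the configuration of lines. We prove Theorem~\ref{thm-main} in \S\ref{sec-alg} and Theorem~\ref{thm-AJ} in \S\ref{sec-AJ}.

\subsection{Conventions}

We fix a Calabi--Yau threefold $\cX$ over $W$. By Serre duality, $\rH^2(X,\cO_X)=0$. All fields of characteristic $p$ are subfields of a fixed $\Fbar$. A bar over a scheme, point, morphism, or ring element denotes reduction modulo $p$. Tangent spaces and spaces of sections on special fibers are taken over $\Fbar$. Curves are proper and may be disconnected.

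Let $A$ be $W_n(k)$ or $W(k)$. If $f\colon Z\to\cX_A$ is finite and $Z$ is flat over $A$, then $f_*\cO_Z$ is a perfect complex, and we write $[Z]\in\rK_0(\cX_A)$ for its class. This class is compatible with base change in $A$.

\section{Rigid curves}\label{sec-rigid}

In this section $k$ is an algebraic extension of $\kappa$ and $A=W_n(k)$.

\subsection{Lifting}

\begin{definition}
An \emph{immersed curve} over $A$ is a morphism $f\colon Z\to\cX_A$ such that $Z$ is proper and flat over $A$, the special fiber $\bar Z$ is a curve with at worst nodes, and $\bar f$ is unramified. We write $N_Z$ for the normal bundle of $\bar f$, a bundle of rank $2$ on $\bar Z$. The curve is \emph{rigid} if $\rH^0(N_Z)=0$.
\end{definition}

Adjunction gives $\det N_Z\cong\omega_{\bar Z}$, so $N_Z\cong N_Z^\vee\otimes\omega_{\bar Z}$. By Serre duality, a rigid curve also satisfies $\rH^1(N_Z)=0$.

\begin{lemma}\label{lem-lift}
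If $Z$ is a rigid immersed curve over $A$, then $[Z]$ lies in the image of $\rK_0(\cX_{W(k)})$.
\end{lemma}

\begin{proof}
The cotangent complex of $\bar f$ is $N_Z^\vee[1]$. Hence the obstruction to extending a flat lift of $f$ over $W_m(k)$ to one over $W_{m+1}(k)$ lies in $\rH^1(N_Z)=0$ \cite[III.2.1]{Ill}. We obtain a compatible system of flat lifts, each finite over the corresponding reduction of $\cX$. The existence theorem, applied to their structure sheaves, gives a finite $\cX_{W(k)}$-scheme which is flat over $W(k)$ and restricts to $Z$.
\end{proof}

\subsection{Gluing}

\begin{definition}
Let $f\colon Z\to\cX_A$ be an immersed curve which is smooth over $A$. A \emph{crossing} is a pair of points $z,z'\in Z(A)$ with the same image $x\in\cX(A)$, such that the tangent lines $\tau,\tau'\subset T_{\bar x}X$ of $\bar Z$ at $\bar z,\bar z'$ are distinct. Its \emph{functional} is the map to a one-dimensional space
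\[
\rH^0(N_Z)\longrightarrow T_{\bar x}X/(\tau+\tau'),\qquad v\longmapsto v(\bar z)-v(\bar z').
\]
We say $v$ \emph{preserves} the crossing if it lies in the kernel. A set of crossings is \emph{disjoint} if all the points occurring in it have distinct reductions in $\bar Z$.
\end{definition}

Note that the equality $f(z)=f(z')$ is required over $A$, whereas the functional depends only on the special fiber.

\begin{proposition}\label{prop-glue}
Let $Z$ be a smooth immersed curve over $A$ with a finite disjoint set of crossings. Assume that no nonzero section of $N_Z$ preserves all of them. Then gluing $Z$ along a suitable subset of these crossings gives a rigid immersed curve $Z'$ over $A$. The class $[Z]-[Z']$ is a sum of classes of $A$-points of $\cX$.
\end{proposition}

\begin{proof}
Choose crossings $(z_i,z_i')$ whose functionals $h_i$ form a basis of $\rH^0(N_Z)^\vee$, and identify $z_i$ with $z_i'$ for each $i$. The result $Z'$ is an immersed curve over $A$, since the two tangent lines at each crossing are distinct. The claim about classes follows from the exact sequence
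\[
0\to\cO_{Z'}\to\cO_Z\to\textstyle\bigoplus_i A\to0.
\]

To prove rigidity we work on the geometric special fiber. Let $s\in\rH^0(N_{Z'})$, and regard it as a rational section of $N_Z$. At the $i$th node choose formal coordinates $x,y,w$ on $X$ in which the branches through $\bar z_i$ and $\bar z_i'$ are the $x$-axis and the $y$-axis. Their union has ideal $(xy,w)$. If $s$ sends these generators to $a$ and $b$, then on the two branches it equals
\[
\frac{a}{x}\,\partial_y+b\,\partial_w
\qquad\text{and}\qquad
\frac{a}{y}\,\partial_x+b\,\partial_w.
\]
Let $a_i$ be the value of $a$ at the node.

Let $\Omega$ be a nowhere vanishing $3$-form on $X$, and let $u_i\neq0$ be the coefficient of $dx\wedge dy\wedge dw$ in $\Omega$ at the node. For $v\in\rH^0(N_Z)$, the contraction $\Omega(s,v,-)$ is a rational $1$-form on $\bar Z$, regular away from the chosen crossings. If $v_w$ denotes the $\partial_w$-component of $v$, its residues at $\bar z_i$ and $\bar z_i'$ are $u_ia_iv_w(\bar z_i)$ and $-u_ia_iv_w(\bar z_i')$. Normalize $h_i$ by $h_i(v)=v_w(\bar z_i)-v_w(\bar z'_i)$. The residue theorem gives
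\[
\sum_i u_ia_i\,h_i(v)=0\qquad\text{for all }v\in\rH^0(N_Z).
\]
As the $h_i$ are independent, every $a_i$ vanishes, so $s\in\rH^0(N_Z)$. Its $\partial_w$-components at $\bar z_i$ and $\bar z_i'$ both equal the value of $b$ at the node, so $h_i(s)=0$. As the $h_i$ span, $s=0$.
\end{proof}

\subsection{\'Etale covers}

The crossings we construct will not be disjoint. We separate them by passing to covers which have no new deformations. For $g\geq2$, put $c(g)=3^{g-1}g!$.

\begin{lemma}\label{lem-cover}
Let $\Gamma$ be a smooth geometrically connected curve of genus $g\geq2$ over $k$, with Jacobian $J$, and let $\theta$ be a line bundle of degree $g-1$. Let $\ell\neq p$ be a prime with $\ell>2c(g)+1$. Assume that $k$ has no extension of degree $\ell$ and that the points of $J[\ell]$ are $k$-rational. Then for every $j\geq1$ there is a $\mu_{\ell^j}$-torsor $\Gamma'\to\Gamma$ which splits over every $k$-point of $\Gamma$ and satisfies $\rH^0(\Gamma',\theta|_{\Gamma'})=\rH^0(\Gamma,\theta)$.
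\end{lemma}

\begin{proof}
Let $\Theta\subset J$ be the theta divisor of those $M$ with $\rH^0(\theta\otimes M)\neq0$. The system $|3\Theta|$ is very ample, so $g-1$ general members through the origin meet $[\ell^i](\Theta)$ in a finite set. Pulling them back by $[\ell^i]$, we see that $\Theta$ contains at most
\[
\Theta\cdot(3\ell^{2i}\Theta)^{g-1}=c(g)\,\ell^{2i(g-1)}
\]
points of $J[\ell^i]$.

Choose $M$ uniformly among the points of exact order $\ell^j$. For $1\leq i\leq j$, fewer than $\ell^i$ of its powers have exact order $\ell^i$. Each is uniformly distributed among the points of that order, of which there are at least $\ell^{2gi}/2$. So the probability that some nontrivial power of $M$ lies on $\Theta$ is at most $\sum_{i\geq1}2c(g)\ell^{-i}<1$. Fix $M$ for which none does.

The Galois group of $k$ is procyclic and has no nontrivial quotient of $\ell$-power order. It therefore acts trivially on $J[\ell^j]$, and on $\mu_{\ell^j}$ by the Weil pairing. Since $k$ has trivial Brauer group, $M$ is a line bundle over $k$, and it defines a $\mu_{\ell^j}$-torsor $\Gamma'$. The fiber over a $k$-point is a torsor under a constant $\ell$-group, hence split. Finally, $\rH^0(\Gamma',\theta|_{\Gamma'})=\bigoplus_{i=0}^{\ell^j-1}\rH^0(\Gamma,\theta\otimes M^i)$, and only the term $i=0$ can be nonzero.
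\end{proof}

\section{Configurations of curves}\label{sec-lines}

\subsection{Choosing a projection}

Choose a very ample line bundle $\cO(1)$ on $\cX$ such that
\begin{equation}\label{eq-ACM}
\rH^1(X,\cO(j))=\rH^2(X,\cO(j))=0\qquad\text{for all }j\in\bZ.
\end{equation}
Any sufficiently high power of an ample bundle works, by Serre vanishing and duality. Let $\delta$ be its degree, and put $g=\delta+1$.

Four general sections over $\Fbar$ define a finite flat morphism $\pi\colon X_{\Fbar}\to\bP^3$ of degree $\delta$. Call a point of $\bP^3$ \emph{good} if $\pi$ is \'etale over it, and a line \emph{good} if its preimage is smooth. By Bertini's theorem, both conditions define nonempty open sets. The preimage of a good line is a connected curve of genus $g$ with normal bundle $\cO(1)^{\oplus2}$, and $\cO(1)$ has degree $g-1$ on it.

Fix a prime $\ell\neq p$ with $\ell>2c(g)+1$, and let $k_\ell=\bigcup_i\bF_{p^{\ell^i}}$.

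\begin{lemma}\label{lem-frame}
After composing $\pi$ with an automorphism of $\bP^3$, all points and lines defined over $k_\ell$ are good.
\end{lemma}

\begin{proof}
Choose nonzero forms $\Phi$ on $\bP^3$ and $\Psi$ on the Grassmannian of lines which vanish on the points and lines that are not good. For independent vectors $a,b\in k_\ell^4$, the expression
\[
\det(\gamma)\,\Phi(\gamma a)\,\Psi(\gamma a\wedge\gamma b)
\]
is a nonzero polynomial in the entries of a $4\times4$ matrix $\gamma$. Its degree is less than a fixed integer $d$, and its coefficients lie in a fixed finite extension $k'$ of $k_\ell$. The field $k'$ has extensions of every large prime degree, so we can choose $\alpha\in\Fbar$ of degree at least $d^{16}$ over $k'$. Let the entries of $\gamma$ be $\alpha^{d^i}$ for $0\leq i\leq15$. Distinct monomials then become distinct powers of $\alpha$ with exponent less than $d^{16}$, so none of the polynomials vanishes at $\gamma$. Replace $\pi$ by $\gamma^{-1}\circ\pi$.
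\end{proof}

\begin{situation}\label{sit}
Choose $\pi$ as in Lemma~\ref{lem-frame}. It is defined over a finite extension $\kappa_0$ of $\kappa$. By \eqref{eq-ACM} it lifts to a finite flat morphism over $W(\kappa_0)$, again denoted $\pi$. Let $\kappa_\ell$ be the extension of $\kappa_0$ of degree $\delta!\cdot|\GL_{2g}(\bF_\ell)|$. Fix an algebraic extension $k/\kappa_\ell$ and an integer $n\geq1$, and put
\[
F=k\cdot k_\ell,\qquad A=W_n(F),\qquad A_0=W_n(k_\ell).
\]
Let $\Delta\subset\bP^3$ be the union of the finitely many conjugates over $k_\ell$ of the branch locus of $\bar\pi$, and let $\Sigma=\bar\pi^{-1}(\Delta)$. Finally, let
\[
\Xi=(d\bar\pi)^{-1}\,\rH^0(X,\bar\pi^*T_{\bP^3}).
\]
This is a finite-dimensional space of rational vector fields on $X$, regular wherever $\bar\pi$ is \'etale. If $E$ is a smooth immersed curve and no component of $\bar E$ maps into the ramification locus, we write $\xi_E$ for the rational section of $N_E$ induced by $\xi\in\Xi$.
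\end{situation}

The field $\kappa_\ell$ does not depend on $n$. The field $F$ has no extension of degree $\ell$, and it contains every extension of $\kappa_0k_\ell$ whose degree divides $\delta!$ or $|\GL_{2g}(\bF_\ell)|$. In particular:
\begin{equation}\label{eq-split}
\text{for $a\in\bP^3(A_0)$, the fiber $\pi^{-1}(a)\subset\cX_A$ is a disjoint union of $A$-points.}
\end{equation}
We remain in Situation~\ref{sit} until the end of \S\ref{sec-alg}.

\subsection{The configuration of lines}

Let $\bF_q\subset k_\ell$ be a finite field with $q>2$, and let $B=W_n(\bF_q)$. A \emph{$B$-line} is the projectivization of a direct summand of rank $2$ in $B^4$. Each $B$-line $L$ gives a smooth curve $\Gamma_L=\pi^{-1}(L_A)\subset\cX_A$.

Consider the disjoint union of the finitely many curves $\Gamma_L$. Distinct $B$-lines give distinct components even when their reductions agree. Suppose $L$ and $L'$ have distinct reductions and contain a common $B$-point $a$. By \eqref{eq-split}, each point of $\pi^{-1}(a)$ gives a crossing of $\Gamma_L$ with $\Gamma_{L'}$. We call these the \emph{standard crossings}.

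\begin{proposition}\label{prop-net}
Suppose a family of sections $v_L\in\rH^0(N_{\Gamma_L})$ preserves all standard crossings. Then there is $\xi\in\Xi$ such that $v_L=\xi_{\Gamma_L}$ for all $L$.
\end{proposition}

\begin{proof}
We have $\rH^0(N_{\Gamma_L})=\rH^0(\bar L,N_{\bar L/\bP^3}\otimes\bar\pi_*\cO_X)$. The fiber of $\bar\pi_*\cO_X$ at a good point is the space of functions on its preimage. So the hypothesis says that for $L,L',a$ as above, $v_L(\bar a)$ and $v_{L'}(\bar a)$ have the same image in
\[
\bigl(T_{\bar a}\bP^3/(T_{\bar a}\bar L+T_{\bar a}\bar L')\bigr)\otimes\bar\pi_*\cO_X.
\]
We must show that the $v_L$ come from one section of $T_{\bP^3}\otimes\bar\pi_*\cO_X$.

By \eqref{eq-ACM} and Horrocks's criterion \cite{Hor}, $\bar\pi_*\cO_X$ is a direct sum of line bundles $\cO(-j)$. Here $j\geq0$, since $\rH^0(X,\cO(-1))=0$. We may treat each summand separately. So let $v_L$ now be a section of $N_{\bar L/\bP^3}(-j)\cong\cO(1-j)^{\oplus2}$. For $j\geq2$ there is nothing to prove.

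For each $B$-point $a$ there is a unique vector $\eta(a)$ in the fiber of $T_{\bP^3}(-j)$ at $\bar a$ which induces $v_L(\bar a)$ for every $L$ through $a$. Indeed, three lines through $a$ with independent tangent directions determine such a vector. Any other line through $a$ is independent from two of the three, and compatibility with these two forces its normal vector to be the one induced by $\eta(a)$.

\emph{The case $j=1$.} Let $V=\Fbar^{\,4}=\rH^0(T_{\bP^3}(-1))$, and identify points and lines with subspaces of $V$. Then $v_L\in V/\bar L$ and $\eta(a)\in V/\bar a$. Fix a $B$-point $a_0$ and a vector $w$ spanning $\bar a_0$. Subtracting an element of $V$, we may assume $\eta(a_0)=0$. Then $v_L=0$ for all $L$ through $a_0$. So if $\bar a\neq\bar a_0$, we have $\eta(a)=\lambda(a)w$ for a scalar $\lambda(a)$. If $\bar a_0,\bar a,\bar a'$ are not collinear, the line through $a$ and $a'$ shows that $\lambda(a)=\lambda(a')$. Hence $\lambda$ is constant, and after subtracting $\lambda w$ it is zero. Every line contains a point $a$ with $\bar a\neq\bar a_0$, so all $v_L$ now vanish.

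\emph{The case $j=0$.} Subtracting a vector field on $\bP^3$, we may assume that $\eta$ vanishes at the five points of the standard projective frame. In affine coordinates these are $(0,0,0)$, $(1,1,1)$, and the points at infinity of the three axes. Write $\eta=(\eta_1,\eta_2,\eta_3)$ on $B^3$.

Along an affine line with parameter $t$, the normal components of $\eta$ are affine functions of $\bar t$. They are constant if the section vanishes at infinity. Applying this to lines parallel to the axes, we see that $\eta_i$ depends only on the $i$th coordinate. The line $t\mapsto(t,t,t)$ contains two points of the frame, so its section vanishes. It follows that
\[
\eta(x_1,x_2,x_3)=(f(x_1),f(x_2),f(x_3))
\]
for a function $f\colon B\to\Fbar$ with $f(0)=f(1)=0$.

The line $t\mapsto(t,at+b,0)$ shows that $f(at+b)-\bar af(t)$ is an affine function of $\bar t$. Evaluating at $t=0$ and $t=1$ gives
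\[
f(at+b)=\bar af(t)+f(b)+\bar t\,\bigl(f(a+b)-f(b)\bigr)\qquad\text{for all }a,b,t\in B.
\]
For $b=0$ this is the Leibniz rule $f(at)=\bar af(t)+\bar tf(a)$. For $a=1$ it reads
\[
f(t+b)-f(t)-f(b)=\bar t\,\bigl(f(1+b)-f(b)\bigr).
\]
The left side is symmetric in $t$ and $b$, so the right side equals $f(2)\,\bar t\,\bar b$. Taking $b=t$ and using the Leibniz rule, we find $f(2)\,\bar t=f(2)\,\bar t^{\,2}$ for all $t$. As $q>2$, this forces $f(2)=0$, so $f$ is additive. If $t$ is a Teichm\"uller element, then $f(t)=f(t^q)=0$ by the Leibniz rule. These elements generate $B$ additively, so $f=0$.

Thus $\eta$ vanishes on $B^3$, and $v_L=0$ for every line containing a point of $B^3$. Every $B$-point lies on two such lines with distinct reductions. Hence $\eta$ vanishes everywhere, and so do all the $v_L$.
\end{proof}

\subsection{Rational curves through a point}

A point of $\bP^3(A)$ need not lie on any line defined over $A_0$. We reach it with rational curves of higher degree. For a morphism $\rho\colon\bP^1_{A_0}\to\bP^3_{A_0}$, write $E_\rho=\cX_A\times_{\bP^3_A}\bP^1_A$.

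\begin{lemma}\label{lem-rational}
Let $x\in\cX(A)$ with $\bar x\notin\Sigma$, and let $\Pi\subset T_{\bar x}X$ be a plane. There is a morphism $\rho$ over $A_0$ such that $E_\rho$ is a smooth immersed curve having an $A$-point over $x$ whose tangent line does not lie in $\Pi$.
\end{lemma}

\begin{proof}
Choose homogeneous coordinates $a\in W_n(k')^4$ for $\pi(x)$, where $k'\subset F$ is finite over $k_\ell$. Write $W_n(k')=A_0[\alpha]=A_0[t]/(P)$, with $P$ monic of degree $s$ and $\bar P$ separable. Choose $\rho_0\in A_0[t]^4$ of degree less than $s$ with $\rho_0(\alpha)=a$. We take
\[
\rho=\rho_0+P\sigma,\qquad \sigma\in A_0[t]^4,\quad\deg\sigma\leq1,
\]
regarded as a tuple of sections of $\cO_{\bP^1}(s+1)$. Then $\rho(\alpha)=a$. We need $\bar\rho$ to be an unramified morphism transverse to $\bar\pi$, with derivative at $\bar\alpha$ outside $d\bar\pi(\Pi)$. Since $k_\ell$ is infinite, it suffices to check this for general $\bar\sigma$ over $\Fbar$.

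At a root of $\bar P$, the value of $\bar\rho$ is conjugate to $\bar a$ over $k_\ell$, so it is a good point by the definition of $\Sigma$. The derivative at that root can be prescribed arbitrarily. Hence the required conditions hold at all roots of $\bar P$ for general $\bar\sigma$.

At any other point of $\bP^1$, the first-order jet of the tuple $\bar\rho$ can be prescribed arbitrarily. Having a base point there is a condition of codimension $4$. Otherwise the derivative is a point of the six-dimensional total space of $T_{\bP^3}$, and it must avoid three loci:
\begin{enumerate}
\item the zero section;
\item the images of $d\bar\pi_y$, for points $y$ where this map has rank $2$;
\item the tangent spaces at $\bar\pi(y)$, for points $y$ where $d\bar\pi_y$ has rank at most $1$.
\end{enumerate}
The first has dimension $3$ and the second has dimension at most $4$. The points $\bar\pi(y)$ in the third form a closed set which misses a good line, so this set has dimension at most $1$ and the locus has dimension at most $4$. Failure at a given point of $\bP^1$ thus has codimension at least $2$ in the space of $\bar\sigma$. So for general $\bar\sigma$ it occurs nowhere.
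\end{proof}

\subsection{Detecting poles}

\begin{lemma}\label{lem-poles}
There are smooth curves $D_1,\dots,D_r\subset\cX_A$, each cut out by two sections of $\cO(1)$ and with $\bar D_i\not\subset\Sigma$, such that for every nonzero $\xi\in\Xi$ some $\xi_{D_i}$ has a pole.
\end{lemma}

\begin{proof}
Let $\xi\neq0$. Since $\rH^0(X,T_X)=0$, it has a pole along an irreducible surface $S$. Near a general point $y\in S$ we can write $\xi=\tau/w^m$, where $m\geq1$, the function $w$ defines $S$, and $\tau$ is a regular vector field with $\tau(y)\neq0$. If a smooth curve $D\not\subset\Sigma$ passes through $y$ and $\tau(y)\notin T_yD$, then $\xi_D$ has a pole.

The pairs consisting of a point of $S$ and a codimension $2$ linear section through it form an irreducible variety. It surjects onto the space of such linear sections, and the conditions above hold on a dense open subset of it. Hence $\xi_D$ has a pole for a general linear section $D$, which we may choose over the infinite field $F$.

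For each $D$, the fields $\xi$ with $\xi_D$ regular form a linear subspace of $\Xi$. Since $\Xi$ is finite-dimensional, finitely many curves suffice. Their equations lift to $A$ by \eqref{eq-ACM}.
\end{proof}

\section{Proof of the algebraization theorem}\label{sec-alg}

\subsection{Algebraizable classes}

Call a class in $\rK_0(\cX_A)$ \emph{algebraizable} if it comes from $\rK_0(\cX_{W(k')})$ for some finite extension $k'/k$ inside $F$. The algebraizable classes form a subring.

\begin{lemma}\label{lem-easy}
The following classes are algebraizable:
\begin{enumerate}
\item the class of a line bundle, or of a complete intersection curve;
\item $[Z]$, for a rigid immersed curve $Z$;
\item $[P]$, for a finite \'etale $A$-scheme $P$ with a morphism to $\cX_A$;
\item $[E_\rho]$, for a finite morphism $\rho\colon\bP^1_{A_0}\to\bP^3_{A_0}$;
\item $[\Gamma']$, for a $\mu_{\ell^j}$-torsor $\Gamma'$ over one of the curves $\Gamma_L$.
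\end{enumerate}
\end{lemma}

\begin{proof}
Each object descends to $W_n(k')$ for some finite extension $k'/k$ inside $F$. Line bundles lift because $\rH^2(X,\cO_X)=0$, and the Koszul complex gives the rest of (1). Part (2) is Lemma~\ref{lem-lift}, and (3) follows from the smoothness of $\cX$. For (4), flatness of $\pi$ gives $[E_\rho]=\pi^*[\rho_*\cO]$, and $\rK_0(\bP^3_A)$ is generated by line bundles.

In (5), the pushforward of $\cO_{\Gamma'}$ to $\Gamma_L$ is a sum of line bundles. By Bertini's theorem over $F$ and Serre vanishing, each has the form $\cO(P-P')$ with $P$ and $P'$ finite \'etale over $A$. So the claim follows from (1) and (3).
\end{proof}

\subsection{Making a curve rigid}

We will use the following observation twice.

\begin{lemma}\label{lem-pin}
Let $E$ be a smooth immersed curve over $A$, and let $V$ be a finite-dimensional space of rational sections of $N_E$. Let $S\subset E(A)$ be a set whose reductions are Zariski dense in $\bar E$. For each $z\in S$, suppose given two smooth immersed curves crossing $E$ at $z$, whose tangent lines span the fiber of $N_E$ at $\bar z$.

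Then there are finitely many $z_i\in S$, with distinct reductions at which all elements of $V$ are regular, and a choice of one of the two curves at each $z_i$, with the following property. If $w\in V$ and each $w(\bar z_i)$ lies in the image of the tangent line of the chosen curve, then $w=0$.
\end{lemma}

\begin{proof}
Suppose that a nonzero $w\in V$ satisfies the conditions chosen so far. By density there is $z\in S$ whose reduction is new, is not a pole of any element of $V$, and satisfies $w(\bar z)\neq0$. For one of the two curves at $z$, the section $w$ violates the corresponding condition. Adding this condition lowers the dimension of the space of solutions, so the process terminates.
\end{proof}

\begin{proposition}\label{prop-curve}
Let $C\subset\cX_A$ be a smooth curve over $A$ such that $\bar C$ is geometrically connected and not contained in $\Sigma$. Then $[C]$ is algebraizable.
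\end{proposition}

\begin{proof}
Let $D=C\sqcup D_1\sqcup\dots\sqcup D_r$, with $D_i$ as in Lemma~\ref{lem-poles}. We enlarge $D$ to a curve to which Proposition~\ref{prop-glue} applies.

\begin{step}
Attach preimages of rational curves to $D$.
\end{step}

Each component of $\bar D$ is geometrically connected and defined over a finite subfield of $F$. Since $F$ is infinite, the Weil bounds show that each has infinitely many $F$-points outside $\Sigma$. These lift to $A$-points by smoothness. At each such point, Lemma~\ref{lem-rational} provides two curves $E_\rho$ crossing $D$ whose tangent lines span the normal space.

Apply Lemma~\ref{lem-pin} to the space spanned by $\rH^0(N_D)$ and the sections $\xi_D$ for $\xi\in\Xi$. We obtain curves $E_1,\dots,E_s$ of the form $E_\rho$, each with one chosen crossing with $D$.

\begin{step}
Attach preimages of lines to each $E_i$.
\end{step}

Write $E_i=E_\rho$. For $t\in\bP^1(A_0)$, the fiber of $E_i\to\bP^1_A$ over $t$ is $\pi^{-1}(\rho(t))$, which consists of $A$-points by \eqref{eq-split}. Their reductions are dense in $\bar E_i$, because $k_\ell$ is infinite and $\bar E_i$ is finite over $\bP^1$. Discard the points with the same reduction as the one used in Step~1. Through $\rho(t)$ there are two lines over $A_0$ whose directions, together with that of $\bar\rho$, are independent. Their preimages cross $E_i$ at each point of this fiber.

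Apply Lemma~\ref{lem-pin} to the space spanned by $\rH^0(N_{E_i})$ and the sections $\xi_{E_i}$. This selects finitely many crossings of $E_i$ with curves $\Gamma_L$. Choose $\bF_q\subset k_\ell$ with $q>2$ so that all the lines selected, for all $i$, are defined over $B=W_n(\bF_q)$. Put
\[
Z=D\ \sqcup\ \bigsqcup_i E_i\ \sqcup\ \bigsqcup_{L}\Gamma_L,
\]
where $L$ runs over all $B$-lines. Equip $Z$ with the crossings chosen so far and with all standard crossings.

\begin{step}
No nonzero section of $N_Z$ preserves these crossings.
\end{step}

Let $v$ preserve them. By Proposition~\ref{prop-net}, there is $\xi\in\Xi$ which induces $v$ on every $\Gamma_L$. All our crossings lie where $\bar\pi$ is \'etale, so $\xi$ is regular there. At each crossing of Step~2, the value of $v|_{E_i}-\xi_{E_i}$ therefore lies in the image of the tangent line of $\bar\Gamma_L$. By the choice of these crossings, $v|_{E_i}=\xi_{E_i}$. In the same way, the crossings of Step~1 give $v|_D=\xi_D$. In particular $\xi_D$ is regular, so $\xi=0$ by Lemma~\ref{lem-poles}. Hence $v=0$.

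\begin{step}
Make the crossings disjoint, and glue.
\end{step}

The points used on $D$ and on the $E_i$ already have distinct reductions. Choose $j$ so that $\ell^j$ exceeds the total number of crossings. Each $\bar\Gamma_L$ is defined over $\kappa_0k_\ell$, so the $\ell$-torsion of its Jacobian is $F$-rational. Lemma~\ref{lem-cover}, applied over $F$ with $\theta=\cO(1)$, gives a $\mu_{\ell^j}$-torsor over $\bar\Gamma_L$. It lifts uniquely to a torsor $\Gamma_L'\to\Gamma_L$, which splits over every $A$-point. Since $N_{\Gamma_L}=\cO(1)^{\oplus2}$, we have $\rH^0(N_{\Gamma'_L})=\rH^0(N_{\Gamma_L})$.

Replace each $\Gamma_L$ by $\Gamma_L'$, and lift the crossings so that they become disjoint. This changes neither $\rH^0(N_Z)$ nor the functionals. Proposition~\ref{prop-glue} now gives a rigid immersed curve $Z'$ such that
\[
[C]+\sum_i[D_i]+\sum_i[E_i]+\sum_L[\Gamma_L']-[Z']
\]
is a sum of classes of $A$-points. By Lemma~\ref{lem-easy}, $[C]$ is algebraizable.
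\end{proof}

\subsection{Reduction to curves}

\begin{proposition}\label{prop-all}
Every class in $\rK_0(\cX_A)$ is algebraizable.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem-easy}(1), it suffices to treat a vector bundle $G$ of rank $r\geq2$, and we may twist it by a high power of $\cO(1)$. So we may assume that global sections of $\bar G$ generate its first-order jets at every point, and that
\begin{equation}\label{eq-van}
\rH^1(\bar G)=\rH^1(\bar G\otimes\det\bar G^{-1})=\rH^2(\det\bar G^{-1})=0.
\end{equation}

Choose a general map $\cO^{\oplus(r-1)}\to\bar G$ over $F$. At a given point, having a kernel is a condition of codimension $2$, and having a kernel of dimension at least $2$ is a condition of codimension at least $6$. Having a one-dimensional kernel without being transverse to this stratum is a condition of codimension $4$ on the first-order jet. Hence the degeneracy locus is empty or a smooth curve, and it meets $\Sigma$ in a finite set.

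Lift the map to $A$ using \eqref{eq-van}, and let $C$ be the degeneracy locus of the lift. The complex $0\to\cO^{\oplus(r-1)}\to G\to\det G$ is exact modulo $p$ by the Hilbert--Burch theorem. It is therefore exact over $A$, and its cokernel $\cO_C\otimes\det G$ is flat over $A$. Thus $C$ is smooth over $A$, and
\[
[G]=(r-1)+[\det G]\,(1-[C]).
\]
The same complex and \eqref{eq-van} show that the ideal sheaf of $\bar C$ has vanishing $\rH^1$. So $\bar C$ is empty or geometrically connected, and we conclude by Proposition~\ref{prop-curve}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
In Situation~\ref{sit}, let $\zeta\in\rK_0(\cX_{W_n(k)})$. The group $\rK_0(\cX_A)$ is the colimit of the groups $\rK_0(\cX_{W_n(k')})$ over the finite extensions $k'/k$ inside $F$. By Proposition~\ref{prop-all}, there is such a $k'$ for which the pullback of $\zeta$ to $W_n(k')$ extends to $\cX_{W(k')}$. Pushing forward along the finite \'etale map $\cX_{W(k')}\to\cX_{W(k)}$, we find that $[k':k]\,\zeta$ extends to $\cX_{W(k)}$. The degree $[k':k]$ is a power of $\ell$.

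Carry this out for two distinct primes $\ell_1,\ell_2$, both different from $p$ and larger than $2c(g)+1$, and put $\kappa'=\kappa_{\ell_1}\kappa_{\ell_2}$. For $k\supset\kappa'$, every element of the cokernel is killed by a power of $\ell_1$ and by a power of $\ell_2$, so it is zero. The last assertion of the theorem follows by pushing forward from $\kappa'$ to $\kappa$.
\end{proof}

\section{The $p$-adic Abel--Jacobi map}\label{sec-AJ}

In this section we assume $p>9$, and we put $T=\rH^3_{\dR}(\cX_K)/\Fil^2$.

\subsection{Continuous Chern classes}

Let $\mathfrak S_s(2)$ be the syntomic complex modulo $p^s$ on the \'etale site of $X$ \cite[\S4]{BEK}. Then $\Lambda=\varprojlim_s\rH^4(X,\mathfrak S_s(2))$ is a finitely generated $\bZ_p$-module. The crystalline cohomology of $X$ in degree $3$ is pure of weight $3$ \cite{KM}, so $1-\varphi/p^2$ is bijective on it, where $\varphi$ is the Frobenius. This gives an exact sequence
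\[
0\longrightarrow T\longrightarrow\Lambda_{\bQ}\longrightarrow\rH^4_{\dR}(\cX_K).
\]
The map $\AJ_p$ is the restriction of the syntomic cycle class to homologically trivial cycles. In terms of the syntomic Chern character,
\begin{equation}\label{eq-AJ}
\AJ_p\bigl(\ch_2(\eta|_{\cX_K})\bigr)=\ch_2^{\syn}(\eta)\in T
\end{equation}
for every $\eta\in\rK_0(\cX)$ such that $\ch_2(\eta|_{\cX_K})$ is homologically trivial.

Bloch, Esnault, and Kerz define a group $\rK_0^{\cont}$ through which $\rK_0(\cX)\to\varprojlim_n\rK_0(X_n)$ factors. They also define groups $\CH^r_{\cont}$, which map to $\CH^r(X)$ and to syntomic cohomology, and Chern classes from $\rK_0^{\cont}$ to these groups. These classes are compatible with the Chern classes on $X$ and with the syntomic Chern classes on $\cX$. We need three properties of their construction.

\begin{theorem}[Bloch--Esnault--Kerz]\label{thm-BEK}
With this notation:
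\begin{enumerate}
\item The inclusion $T\to\Lambda_{\bQ}$ factors through the kernel of $(\CH^2_{\cont})_{\bQ}\to\CH^2(X)_{\bQ}$.
\item Let $\psi\colon\rK_0^{\cont}\to\Lambda$ be the homomorphism $c_1^2-2c_2=2\ch_2^{\syn}$. For every $s$ there is an $n$ such that the image of $\psi(\zeta)$ in $\rH^4(X,\mathfrak S_s(2))$ depends only on the image of $\zeta$ in $\rK_0(X_n)$.
\item The Chern character $(\rK_0^{\cont})_{\bQ}\to\bigoplus_{r\leq3}(\CH^r_{\cont})_{\bQ}$ is an isomorphism.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) comes from the fundamental triangles of \cite[\S5 and \S7]{BEK} for the syntomic and motivic complexes. Their common first term is rationally the truncated de Rham complex $\Omega^{<2}[-1]$, whose fourth cohomology is $T$. Part (2) holds because the Chern classes are defined in \cite[\S9]{BEK} by morphisms of pro-objects, from the $\rK$-theory of the system $(X_n)$ to the system of motivic complexes. Part (3) is \cite[Theorem~11.1]{BEK}, whose hypothesis is $p>\dim X+6$.
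\end{proof}

\subsection{Proof of Theorem~\ref{thm-AJ}}

Let $y\in T$. By parts (1) and (3) of Theorem~\ref{thm-BEK}, there is a rational continuous class whose syntomic $\ch_2$ is $y$ and whose Chern character restricts to zero on $X$. The Chern character is injective on $\rK_0(X)_{\bQ}$. So after clearing denominators and torsion, we obtain $\zeta\in\rK_0^{\cont}$ and an integer $N\geq1$ with
\begin{equation}\label{eq-zeta}
\zeta|_X=0\qquad\text{and}\qquad\ch_2^{\syn}(\zeta)=Ny.
\end{equation}

By Theorem~\ref{thm-main}, for every $n$ there is $\eta_n\in\rK_0(\cX)$ with $\eta_n|_{X_n}=e\,\zeta|_{X_n}$, where $e$ is independent of $n$. Since $\eta_n|_X=0$, the comparison of crystalline and de Rham cohomology shows that $\ch_2(\eta_n|_{\cX_K})$ is homologically trivial. By Theorem~\ref{thm-BEK}(2), the classes $\psi(\eta_n)$ converge to $e\,\psi(\zeta)$ in $\Lambda$. So \eqref{eq-AJ} gives
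\[
\lim_{n\to\infty}\AJ_p\bigl(\ch_2(\eta_n|_{\cX_K})\bigr)=eNy.
\]
The $\bQ_p$-span of the image of $\AJ_p$ is closed in the finite-dimensional space $T$, so it contains $y$. \qed

\begin{remark}\label{rem-sharp}
The map in Question~\ref{q-alg} is not rationally surjective for $\cX$. Suppose it were. By Theorem~\ref{thm-BEK}(2), $\psi$ depends only on the image of a class in $\varprojlim_n\rK_0(X_n)$. Then \eqref{eq-zeta} would show that the image of $\AJ_p$ spans $T$ over $\bQ$.

Now consider the projection $T\to\rH^3(\cX_K,\cO)\cong K$. The invariants of cycles that are algebraically trivial over $\overline K$ come from the first cohomology of curves through correspondences, so they lie in the kernel $\Fil^1/\Fil^2$. The group of cycles modulo algebraic equivalence is countable. Hence the $\bQ$-span of the image of $\AJ_p$ has countable projection to $K$, a contradiction.
\end{remark}

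\end{document}
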